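\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathrsfs,aliascnt}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[capitalise,nameinlink]{cleveref}

\newcommand{\sharedtheorem}[2]{%
  \newaliascnt{#1}{theorem}%
  \newtheorem{#1}[#1]{#2}%
  \aliascntresetthe{#1}%
  \crefname{#1}{#2}{#2s}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\crefname{theorem}{Theorem}{Theorems}
\sharedtheorem{proposition}{Proposition}
\sharedtheorem{lemma}{Lemma}
\sharedtheorem{corollary}{Corollary}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}

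\title[Exceptional fibers of bounded degree]{Exceptional fibers of bounded
degree in families of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an abelian scheme over a curve over a number field has only
polynomially many fibers of degree at most \(d\) with extra
endomorphisms. The curve may be complete, and likely intersections are
included. By a theorem of Masser, it is enough to bound the heights of
these fibers polynomially in \(d\), with polynomially many exceptions. We
obtain such a bound for the larger set of points where the \(\ell\)-adic
Galois image is not open. The proof lifts the points to a cover on which
the class of a point cannot be cancelled by those of its conjugates. We
then apply to the sums of conjugates a form of Vojta's inequality that
gains a square root of the genus on average.
\end{abstract}

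\maketitle

\section{Introduction}\label{sec:intro}

Let \(S\) be a smooth geometrically connected curve over a number field
\(K\), and let \(A\to S\) be an abelian scheme. A point \(s\in S(\Qbar)\)
is \emph{exceptional} if \(\End(A_s)\) has larger rank than the
endomorphism ring of the geometric generic fiber. Such points are often
infinite in number, as for a product of two nonisogenous varying elliptic
curves. It is then natural to count them by their degree \([K(s):K]\). We
show that the count always grows polynomially.

\begin{theorem}\label{thm:main}
There are constants \(c,\kappa>0\), depending only on \(A\to S\), such
that for every \(d\ge1\) the curve \(S\) has at most \(c\,d^\kappa\)
exceptional points of degree at most \(d\).
\end{theorem}

Masser \cite{Mas96} proved that the exceptional points of degree at most
\(d\) and logarithmic height at most \(h\) number
\begin{equation}\label{eq:masser}
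 O\bigl(\max(d,h)^{\kappa}\bigr)
\end{equation}
for some \(\kappa\). The problem is to remove \(h\) from this estimate.
Andr\'e \cite[Chapter~X]{And89} used \(G\)-functions to bound the height
by a power of the degree. He assumed, among other things, that the family
has a completely multiplicative degeneration and that the extra
endomorphisms are of a suitable kind. His method was extended by Daw and
Orr \cite{DO21,DO25}. Recently OpenAI \cite{OAI26a} and Papas
\cite{Pap26} dispensed with the degeneration for two types of unlikely
intersections, in \(\mathcal A_2\) and in \(Y(1)^3\). A different height
bound, due to Habegger \cite{Hab10}, applies to curves in \(Y(1)^2\)
whose two coordinates have different degrees.

The Zilber--Pink conjecture, of which a proof has been announced in
\cite{OAI26b}, asserts finiteness for the points on special subvarieties
of codimension at least two. It says nothing about the points on special
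divisors, and these are the ones that can be infinite in number. For an
arbitrary family, Cadoret and Tamagawa \cite{CT13} proved that there are
finitely many exceptional points of each degree. They showed that the
gonality tends to infinity in certain \(\ell\)-adic towers over \(S\),
and applied Faltings's theorem on subvarieties of abelian varieties. This
gives no polynomial bound. To our knowledge none was known for a general
complete curve in \(\mathcal A_2\), or for a general curve in \(Y(1)^2\)
with coordinates of equal degree.

We also work in an \(\ell\)-adic tower, but we avoid symmetric powers.
A point is replaced by the sum of its conjugates in a Jacobian, and the
main task is to show that this sum is about as large as the point. For
this we work on the square of the curve, at the pair formed by the point
and one conjugate, where the only obstruction comes from correspondences
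that respect the family. Pairs of this kind are used in
\cite[\S\S5 and~7]{Pap26}, following \cite{OAI26a}. We control the
correspondences by the method of Hwang and To \cite{HT12}, which Bakker
and Tsimerman \cite{BT16} applied to modular curves.

\subsection{The height bound}\label{subsec:setup}
Fix a prime \(\ell\). Let \(G\) be the image of the arithmetic
fundamental group \(\pi_1(S)\) acting on the \(\ell\)-adic Tate module of
\(A\). A point \(s\in S(\Qbar)\) gives a subgroup \(G_s\subseteq G\), the
image of \(\Gal(\Qbar/K(s))\). We call \(s\) \emph{\(\ell\)-exceptional}
if \(G_s\) is not open in \(G\). Every exceptional point is
\(\ell\)-exceptional; see \Cref{subsec:proofs}. Let \(h_S\) be a Weil
height for an ample divisor on the smooth completion \(\overline S\).

\begin{theorem}\label{thm:height}
There are constants \(c,\kappa>0\), depending only on \(A\to S\),
\(\ell\) and \(h_S\), with the following property. For every \(d\ge1\),
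the inequality
\[
 h_S(s)\le c\,d^\kappa
\]
holds for all but at most \(c\,d^\kappa\) of the \(\ell\)-exceptional
points of degree at most \(d\).
\end{theorem}

We do not prove that the exceptions are absent. As in Vojta's proof of
the Mordell conjecture, the method counts them without bounding their
heights. This suffices for \Cref{thm:main}, of which the following is a
special case. We write \(\Phi_N\) for the modular polynomials.

\begin{corollary}\label{cor:modular}
Let \(\mathcal C\subset Y(1)^2\) be an irreducible curve over \(\Qbar\)
on which no \(\Phi_N\) vanishes identically. There is \(\kappa>0\) such
that only \(O(d^\kappa)\) points of \(\mathcal C\) of degree at most
\(d\) are zeros of some \(\Phi_N\). In particular, only \(O(d^\kappa)\)
of the \(\Phi_N\) have a non-CM zero of degree at most \(d\) on
\(\mathcal C\).
\end{corollary}

\subsection{Outline of the proof}\label{subsec:outline}
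Let \(s\) be \(\ell\)-exceptional, of degree at most \(d\).

\subsubsection{Covers}
The group \(G_s\) fixes a tensor that the monodromy moves. Reducing it
modulo a power of \(\ell\), we lift \(s\) to a cover without increasing
its degree. We map this cover to a cover \(X\) of the image of a period
map. The genus \(g\) of \(X\) is a large power of \(d\). The sums of
conjugates of the lifted points lie in a subgroup of rank \(O(dg)\) of
the Jacobian of \(X\) (\Cref{sec:covers}).

\subsubsection{Conjugate points}
Every other curve in \(X\times X\) has small intersection with the
diagonal (\Cref{prop:repulsion}). This makes a certain divisor class nef.
An interpolation determinant turns nef classes into height inequalities
with controlled constants (\Cref{prop:nef-height}). As a result, the
N\'eron--Tate product of two points of large height is never very
negative, so there is little cancellation in a sum of \(d\) points.

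\subsubsection{Counting}
Sums of comparable height are counted by Mumford's inequality
\cite{Mum65}. For points of very different heights, Vojta's inequality
\cite{Voj91} bounds the cosine of their angle by \(O(g^{-1/2})\). This is
too weak for a polynomial count. Among \(g\) or more such points,
however, the average absolute value of the cosine is \(O(g^{-1})\)
(\Cref{sec:vojta}). The two bounds together suffice, because the rank is
much smaller than \(g^{3/2}\) (\Cref{sec:counting}).

\subsection{Notation}\label{subsec:notation}
We fix an embedding \(\Qbar\subset\mathbb C\). In
\Cref{sec:covers,sec:repulsion} and \Cref{subsec:proofs}, the constants
in \(\ll\) and \(O(\cdot)\) depend on \(A\to S\), on \(\ell\) and on the
choices made in \Cref{subsec:vectors,subsec:period}. In
\Cref{sec:heights,sec:vojta} and \Cref{subsec:divisors} they are
absolute. For a matrix \(\gamma\), we write \(\|\gamma\|\) for the
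largest absolute value of an entry.

Let \(X\) be a smooth projective curve. On \(X^m\), we write \(F_i\) for
the numerical class of a fiber of the \(i\)-th projection,
\(\Delta_{ij}\) for that of the diagonal \(x_i=x_j\), and
\(P_{ij}:=F_i+F_j-\Delta_{ij}\). If \(m=2\) we write
\(\Delta=\Delta_{12}\). For a curve \(Y\subset X^m\) we set
\(\delta_i:=F_i\cdot Y\).

\section{The covers}\label{sec:covers}

In proving \Cref{thm:height} we are free to enlarge \(K\) and to pass to
a fixed finite \'etale cover of \(S\), since degrees of points change by
a bounded factor. Let \(H\) be the local system of the groups
\(H_1(A_s,\mathbb Z)\), and \(H_\ell:=H\otimes\mathbb Z_\ell\). We may
thus assume that \(G\subseteq1+\ell^2\End(H_\ell)\). Then \(G\) is a
pro-\(\ell\) group, and each element of a closed subgroup is the
exponential of an element of the Lie algebra of that subgroup.

\subsection{Invariant vectors}\label{subsec:vectors}
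Let \(\mathbf M\) be the identity component of the Zariski closure over
\(\mathbb Q\) of the monodromy of \(H\). It is semisimple
\cite[4.2.9]{Del71} and normal in the generic Mumford--Tate group
\cite[Theorem~1]{And92}. Hence the \(\mathbf M\)-isotypic components of
\[
 T:=\bigoplus_k\textstyle\bigwedge^k\End(H_{\mathbb Q})
\]
are polarized rational variations of Hodge structure of weight zero. For
such a component \(V\), let \(V_{\mathbb Z}\) be the lattice induced by
\(H\), and \(V_\ell:=V_{\mathbb Z}\otimes\mathbb Z_\ell\). A vector is
\emph{primitive} if it is not divisible by \(\ell\).

Recall that if a group of integral matrices is Zariski dense in a
connected semisimple group, then its \(\ell\)-adic closure is open in the
\(\mathbb Q_\ell\)-points. Indeed, the Lie algebra of the closure is an
ideal, and the image of the closure in the corresponding quotient is both
finite and Zariski dense. In particular
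\(\mathfrak m:=\Lie\mathbf M\otimes\mathbb Q_\ell\) is the Lie algebra of
the geometric part of \(G\). It is an ideal of \(\mathfrak g:=\Lie G\),
so \(\mathfrak g\) is the sum of \(\mathfrak m\) and its centralizer.
Therefore \(G\) preserves each \(V_\ell\).

\begin{lemma}\label{lem:vector}
If \(s\) is \(\ell\)-exceptional, then \(G_s\) fixes a primitive vector
of \(V_\ell\), for some isotypic component \(V\) of \(T\) on which
\(\mathbf M\) acts nontrivially.
\end{lemma}

\begin{proof}
Put \(\mathfrak g_s:=\Lie G_s\). It is enough to find
\(e\in T\otimes\mathbb Q_\ell\) killed by \(\mathfrak g_s\) but not by
\(\mathfrak m\), and then to project and rescale. Since
\(\mathfrak g=\mathfrak m+\mathfrak g_s\ne\mathfrak g_s\), we have
\(\mathfrak m\not\subseteq\mathfrak g_s\). By \cite{Fal83} the algebra
\(\mathfrak g_s\) is reductive, so it kills its own top exterior power.
If \(\mathfrak m\) does not kill this line, we are done. Otherwise
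\(\mathfrak m\) normalizes \(\mathfrak g_s\), so that
\([\mathfrak m,\mathfrak g_s]\) lies in the ideal
\(\mathfrak m\cap\mathfrak g_s\) of \(\mathfrak m\). The complementary
ideal is then nonzero and commutes with \(\mathfrak g_s\). Any nonzero
element \(e\) of it will do.
\end{proof}

There are finitely many components, so from now on we fix one such \(V\).
We write \(\mathcal S\) for the set of \(s\in S(\Qbar)\) such that
\(G_s\) fixes a primitive vector of \(V_\ell\).

\subsection{The period curve}\label{subsec:period}
The generic Mumford--Tate group \(\mathbf G\subseteq\GL(V)\) of \(V\) is
a quotient of that of \(H\). Its connected period domain \(D\) is
therefore a bounded symmetric domain \cite[\S1.1]{Del79}. The stabilizers
in \(\mathbf G(\mathbb R)^+\) are compact, because \(V\) is polarized of
weight zero. For \(j\ge2\), let \(\Gamma'\) be the group of elements of
\(\mathbf G(\mathbb R)^+\cap\GL(V_{\mathbb Z})\) congruent to \(1\)
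modulo \(\ell^j\). It is a neat arithmetic group. After passing to a
finite cover of \(S\), it contains the monodromy of \(V\). The period map
\(S\to\Gamma'\backslash D\) is algebraic \cite{BB66,Bor72}, and it is
nonconstant since the monodromy is infinite. Let \(C\) be the
normalization of the Zariski closure of its image, and \(\overline C\)
the smooth completion of \(C\). The local system \(V_{\mathbb Z}\)
descends to \(C\).

The curve \(C\) is hyperbolic, since its universal cover has a
nonconstant map to \(D\). The monodromy at each cusp of \(C\) has
infinite order, since otherwise it would be trivial and the map to
\(\Gamma'\backslash D\) would extend across the cusp
\cite[Theorem~9.5]{Gri70}. Increasing \(j\) replaces \(C\) by \'etale
covers whose ramification indices at all cusps tend to infinity. By the
Hurwitz formula, we may thus fix \(j\) so that \(\overline C\) has genus
at least two. By the theorem of de Franchis and Severi,
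\(\overline S\to\overline C\) is then defined over \(\Qbar\). So are the
cusps of \(C\), which are images of cusps of \(S\).

Write \(C=\Pi\backslash\mathfrak H\), with \(\mathfrak H\) the upper half
plane. Let \(\rho:\Pi\to\Gamma\subseteq\Gamma'\) be the monodromy
representation, with image \(\Gamma\), and let
\(\varphi:\mathfrak H\to D\) be the equivariant period map. Since
\(\Gamma\) is neat, it is torsion free and its Zariski closure is
connected. This closure is therefore the image \(\mathbf M_V\) of
\(\mathbf M\) in \(\GL(V)\).

\subsection{Covers of level \texorpdfstring{\(n\)}{n}}\label{subsec:level}
Let \(n\) be a power of \(\ell\), and let
\(e\in V_{\mathbb Z}/nV_{\mathbb Z}\) be primitive, with stabilizer
\(\Gamma_e\subseteq\Gamma\). We set
\[
 X^\circ:=\rho^{-1}(\Gamma_e)\backslash\mathfrak H ,
\]
and call its smooth completion \(X\) a \emph{cover of level \(n\)}. It is
defined over \(\Qbar\), and its degree over \(\overline C\) is
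\(|\Gamma e|\). Its genus \(g\) satisfies
\(|\Gamma e|<g\ll|\Gamma e|\). Composing with a fixed Belyi map on
\(\overline C\) that sends the cusps into \(\{0,1,\infty\}\), we see that
\(X\) has a Belyi map of degree \(O(g)\).

\begin{lemma}\label{lem:fixed}
There is \(\kappa_0>0\) such that \(|\Gamma e|\gg n^{\kappa_0}\), and
such that every \(\gamma\in\Gamma\setminus\{1\}\) fixes a proportion
\(\ll\|\gamma\|^{O(1)}n^{-\kappa_0}\) of the orbit \(\Gamma e\).
\end{lemma}

\begin{proof}
The \(\ell\)-adic closure \(\widehat\Gamma\) is open in
\(\mathbf M_V(\mathbb Q_\ell)\). Let \(\mu\) be its Haar probability
measure, and let \(\mathscr F\) be the space of restrictions to
\(\widehat\Gamma\) of affine linear functions on
\(\End(V_\ell)\otimes\mathbb Q_\ell\). We claim that, for some
\(\kappa_0>0\),
\begin{equation}\label{eq:sublevel}
 \mu\{|f|_\ell\le t\}\ll\bigl(t/\sup|f|_\ell\bigr)^{\kappa_0}
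 \qquad(0\ne f\in\mathscr F,\ t>0).
\end{equation}
Since \(\mathbf M_V\) is unirational, finitely many translates of the
image of a ball under a rational submersion cover \(\widehat\Gamma\). On
each ball \(f\) becomes a polynomial of bounded degree divided by a fixed
polynomial without zeros. The numerator depends linearly on \(f\), and
injectively because \(\mathbf M_V\) is connected. So \eqref{eq:sublevel}
reduces to the same estimate for polynomials of bounded degree on a ball.
That estimate follows from Lagrange interpolation and induction on the
number of variables.

Lift \(e\) to \(V_\ell\). There is no nonzero invariant vector, so
compactness gives \(\sup_{u\in\widehat\Gamma}|ue-e|_\ell\gg1\), uniformly
in the primitive vector \(e\). The first assertion follows from
\eqref{eq:sublevel} with \(t=1/n\), applied to a coordinate of \(ue-e\).

Since \(V\) is isotypic, the ring \(\mathscr O\subseteq\End(V_{\mathbb Z})\)
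generated by \(\Gamma\) is an order in a simple \(\mathbb Q\)-algebra.
The ideal \(\mathscr O(\gamma-1)\mathscr O\) thus has finite index. By
Cramer's rule it contains a positive integer \(N\ll\|\gamma\|^{O(1)}\).
Then \(Ne\in\mathscr O(\gamma-1)\mathscr Oe\), so
\(\sup_u|(\gamma-1)ue|_\ell\ge1/N\). Now apply \eqref{eq:sublevel} to a
coordinate of \((\gamma-1)ue\).
\end{proof}

The sheaf \(V_\ell/nV_\ell\) is represented by a finite \'etale
\(S\)-scheme \(S_n\), defined over \(K\).

\begin{lemma}\label{lem:rank}
After a finite extension of \(K\) independent of \(n\), the following
holds. For every connected component \(S'\) of the \(K\)-scheme \(S_n\),
the group \(\Pic(\overline{S'})\) has rank \(\ll\deg(S'/S)\).
\end{lemma}

\begin{proof}
Enlarge \(K\) so that Galois acts trivially on
\(H^1(S_{\Qbar},\mathbb F_\ell)\). Let \(\Sigma\) be a finite set of
places, containing those above \(\ell\) and \(\infty\), outside which
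\(\overline S\) with its cusps has good reduction and \(A\) extends to an
abelian scheme. The cover \(\pi:S'\to S\) extends to a tame \'etale cover
of this model. By \cite[Expos\'e~XIII]{SGA1} and the criterion of
N\'eron--Ogg--Shafarevich, the abelian variety
\(J':=\Pic^0_{\overline{S'}/K}\) has good reduction outside \(\Sigma\).

Since \(G\) is pro-\(\ell\), the sheaf \(\pi_*\mathbb F_\ell\) is a
successive extension of \(\deg\pi\) copies of \(\mathbb F_\ell\). The
dual of \(J'[\ell]\) embeds in \(H^1(S_{\Qbar},\pi_*\mathbb F_\ell)\). So
\(J'[\ell]\) has \(O(\deg\pi)\) composition factors, all trivial. Let
\(G_\Sigma\) be the Galois group of the maximal extension of \(K\)
unramified outside \(\Sigma\). By descent, the rank of \(J'(K)\) is at
most
\[
 \dim H^1(G_\Sigma,J'[\ell])
 \le\dim J'[\ell]\cdot\dim H^1(G_\Sigma,\mathbb F_\ell)\ll\deg\pi .
 \qedhere
\]
\end{proof}

\section{Intersections with the diagonal}\label{sec:repulsion}

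\begin{proposition}\label{prop:repulsion}
There is \(\kappa_1>0\) with the following property. Let
\(0<\eps\le1/2\), and let \(X\) be a cover of level
\(n\ge\eps^{-\kappa_1}\). Then every irreducible curve \(Y\ne\Delta\) in
\(X\times X\) satisfies
\[
 Y\cdot\Delta\le\eps g\,(\delta_1+\delta_2).
\]
\end{proposition}

We may replace \(\eps\) by a fixed power of it. It is therefore enough to
treat small \(\eps\), and to prove the inequality up to a constant
factor. We shall construct a function on \(X\times X\) with a logarithmic
pole along \(\Delta\) and with little negative curvature.

On a hyperbolic Riemann surface, \(\varrho\) and \(\omega\) denote the
distance and the area form of curvature \(-1\). On a product of two such
surfaces we set \(\Omega:=\omega_1+\omega_2\). We normalize \(dd^c\) so
that \(dd^c\log|z|^2\) is the Dirac mass. Let
\[
 c_D(p,q):=\sup_f\varrho\bigl(f(p),f(q)\bigr)
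\]
be the Carath\'eodory distance on \(D\), where \(f\) runs over the
holomorphic maps to the unit disc. It is invariant, equals the Kobayashi
distance, and is comparable to the Riemannian distance
\cite[Chapter~4]{Kob98}. By the Schwarz lemma,
\(c_D(\varphi z,\varphi z')\le\varrho(z,z')\). We define \(R\) by
\(\cosh(R/2)=1/\eps\).

\subsection{A potential of bounded support}\label{subsec:potential}
For the disc, the next lemma is the computation underlying \cite{HT12}.

\begin{lemma}\label{lem:potential}
There is a continuous nondecreasing function
\(\psi:[0,\infty)\to[-\infty,0]\), vanishing on \([R,\infty)\), such that
\(\psi(t)=2\log\min(1,t)+O(1)\) and
\[
 dd^c\,\psi\bigl(c_D(\varphi z,\varphi z')\bigr)\ge-\eps\,\Omega
 \qquad\text{on }\mathfrak H\times\mathfrak H .
\]
\end{lemma}

\begin{proof}
On the square of the unit disc, put
\[
 u:=\log\sinh^2(\varrho/2)
   =\log|z-z'|^2-\log(1-|z|^2)-\log(1-|z'|^2).
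\]
Off the diagonal, differentiation gives
\[
 dd^cu=\frac{\Omega}{4\pi},\qquad
 du\wedge d^cu\le2(1+e^{-u})\frac{\Omega}{4\pi}.
\]
Let \(\chi\) be the concave function that vanishes for large \(u\) and
satisfies
\[
 \chi'(u)=\frac{\max\bigl(0,(1+e^u)^{-1/2}-\eps\bigr)}{1-\eps}.
\]
Wherever \(\chi'>0\) we have
\(\chi'+2(1+e^{-u})\chi''=-\eps/(1-\eps)\). Hence
\(dd^c\chi(u)\ge-\eps\Omega\) off the diagonal. The inequality extends
across the diagonal, as \(\chi\le0\). We set
\(\psi(t):=\chi(\log\sinh^2(t/2))\).

The function in the statement is continuous, and it is the supremum of
the pullbacks of \(\chi(u)\) by the maps \((f\varphi,f\varphi)\). Each
pullback satisfies the inequality, since \((f\varphi)^*\omega\le\omega\).
So does their supremum.
\end{proof}

\subsection{Short displacements}\label{subsec:displacements}
The cusps of \(C\) have disjoint horoball neighborhoods
\(\{\operatorname{Im}z>1\}/\mathbb Z\). Let \(y\) be the function equal
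to \(\operatorname{Im}z\) on these horoballs and to \(1\) elsewhere. We
pull it back to \(X^\circ\) and \(\mathfrak H\). For \(x\in X^\circ\)
with \(y(x)>1\), let \(w(x)\) be the ramification index over
\(\overline C\) of the cusp whose horoball contains \(x\). Elsewhere put
\(w(x):=1\).

Let \(\mathcal N\subseteq X^\circ\) be the image of the set of
\(z\in\mathfrak H\) such that
\begin{equation}\label{eq:short}
 c_D(\varphi z,\gamma\varphi z)\le2R
\end{equation}
for some \(\gamma\in\Gamma_e\setminus\{1\}\).

\begin{lemma}\label{lem:short}
For each \(z\), only \((y(z)/\eps)^{O(1)}\) elements \(\gamma\in\Gamma\)
satisfy \eqref{eq:short}. Given \(a>0\), if \(\kappa_1\) is large enough,
then \(\area(\mathcal N)\ll\eps^ag\), and \(X^\circ\) has
\(\ll\eps^ag\) cusps.
\end{lemma}

\begin{proof}
Fix a point \(z_0\) and a fundamental domain for \(\Pi\) on which
\(\varrho(z_0,z)\le\log y(z)+O(1)\). For \(z\) in this domain,
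\eqref{eq:short} implies that \(\gamma\) moves \(\varphi z_0\) by at most
\(2R+2\log y(z)+O(1)\). By the Cartan decomposition,
\(\|\gamma\|\le(y(z)/\eps)^{O(1)}\). Since \(\gamma\) is an integral
matrix, this proves the first assertion.

The points of \(X^\circ\) above \(z\) correspond to the elements of
\(\Gamma e\). Those in \(\mathcal N\) correspond to the elements fixed by
one of these \(\gamma\ne1\). For every \(y_1\ge1\), \Cref{lem:fixed}
therefore gives
\[
 \area(\mathcal N)\ll
 g\bigl(y_1^{-1}+(y_1/\eps)^{O(1)}n^{-\kappa_0}\bigr),
\]
and we take \(y_1=\eps^{-a}\). Finally, at each cusp of \(X^\circ\) the
horoball \(y>w\) has area one. It lies in \(\mathcal N\), because the
monodromy at the cusp is nontrivial and \(\varrho(z,z+w)\le1\) there.
\end{proof}

The next lemma is where we use that \(C\) is birational to the image of
the period map.

\begin{lemma}\label{lem:separation}
There is a subset \(\mathcal U\subseteq X^\circ\) of area \(\ll\eps g\)
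with the following property. If \(z,z'\in\mathfrak H\) have images
\(x,x'\in X^\circ\), not both in \(\mathcal U\), then
\[
 \min\bigl(1,\varrho(x,x')\bigr)\le
 e^{O(1/\eps)}\,c_D(\varphi z,\varphi z').
\]
\end{lemma}

\begin{proof}
Embed the Baily--Borel compactification of \(\Gamma'\backslash D\) in a
projective space. By \cite{Bor72}, \(\Gamma'\backslash D\) is
hyperbolically embedded in its compactification. Hence the Fubini--Study
distance between the images of \(p,q\in D\) is \(\ll c_D(p,q)\); see
\cite[\S3.3]{Kob98}. The induced map \(\iota\) from \(\overline C\) to the
projective space is birational onto its image. Let
\(\Xi\subset\overline C\) be a nonempty finite set containing the cusps
and all points above singularities of the image. Fix a smooth metric on
\(\overline C\). The \L{}ojasiewicz inequality gives
\[
 \dist(\iota p,\iota q)\gg\dist(p,\Xi)^{O(1)}\dist(p,q)
 \qquad(p,q\in\overline C).
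\]
The set of points of \(C\) with \(\dist(p,\Xi)<e^{-1/\eps}\) has
hyperbolic area \(\ll\eps\). Let \(\mathcal U\) be its preimage.

Suppose that \(x\notin\mathcal U\), so that \(y(x)\ll1/\eps\). Put
\(t:=c_D(\varphi z,\varphi z')\). We may assume that
\(t\le e^{-a/\eps}\) for a large constant \(a\). The two inequalities
above then give \(\gamma\in\Pi\) with
\(\varrho(z,\gamma z')\le e^{O(1/\eps)}t\). Thus \(\rho(\gamma)\) moves
\(\varphi z\) by at most \(e^{O(1/\eps)}t\le e^{-1/\eps}\), and its first
\(\lfloor e^{1/\eps}\rfloor\) powers satisfy \eqref{eq:short}. By
\Cref{lem:short} they are not all distinct. As \(\Gamma\) is torsion
free, \(\rho(\gamma)=1\). Hence \(\gamma z'\) is a lift of \(x'\), and
the lemma follows.
\end{proof}

\subsection{Gluing at the cusps}\label{subsec:gluing}

\begin{proof}[Proof of \Cref{prop:repulsion}]
\emph{Two potentials.} For \(x,x'\in X^\circ\) with lifts \(z,z'\), set
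\[
 \Psi_1(x,x'):=\sum_{\gamma\in\Gamma_e}
 \psi\bigl(c_D(\varphi z,\gamma\varphi z')\bigr).
\]
Let \(N(x,x')\) be the number of terms in which the distance is at most
\(R\). By \Cref{lem:potential} and the Schwarz lemma,
\begin{equation}\label{eq:psi1}
 dd^c\Psi_1\ge-\eps N\Omega,\qquad
 \Psi_1\le2\log\min(1,\varrho(x,x'))+O(1).
\end{equation}
By the triangle inequality, \(N\le1\) unless both \(x\) and \(x'\) lie in
\(\mathcal N\), and always \(N\le(y(x)/\eps)^{O(1)}\).

We also need a function \(\Psi_0\) on the complete surface \(X\times X\)
with the following properties.
\begin{enumerate}
\item[(a)] For a local equation \(f\) of \(\Delta\), the function
 \(\Psi_0-\log|f|^2\) is smooth. Off \(\Delta\), we have
 \(dd^c\Psi_0\ge-O(1)\,\Omega\).
\item[(b)] If \(y(x)\le3w(x)\), then
 \(\Psi_0(x,x')=2\log\min(1,\varrho(x,x'))+O(1)\).
\item[(c)] On the support of \(\Psi_0\), either \(\varrho(x,x')\le1\), or
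 \(x\) and \(x'\) lie in the same horoball \(y\ge w\).
\end{enumerate}
The injectivity radius of \(X^\circ\) on \(\{y\le4w\}\) is bounded below
independently of \(X\). Cover this set with bounded multiplicity by
coordinate discs of a fixed small radius. At each cusp add the disc
\(y>w\), with the coordinate \(e^{2\pi iz/w}\). The transition maps
between these coordinates \(z_\alpha\) have uniformly bounded
derivatives, and \(|dz_\alpha|^2\ll\omega\). Take a partition of unity
\((\theta_\alpha)\) supported in uniformly smaller discs, and in
\(y>3w\) for the cusps. Take cutoff functions \(\theta'_\alpha\) on the
discs, equal to one on a uniform neighborhood of the support of
\(\theta_\alpha\). All of these may be chosen with uniformly bounded
derivatives. Then we may take
\[
 \Psi_0(x,x'):=\sum_\alpha\theta_\alpha(x)\,\theta'_\alpha(x')
 \log|z_\alpha(x)-z_\alpha(x')|^2 .
\]

\emph{Gluing.} Put \(y_0:=\min(w,\eps^{-2})\) and
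\(\mathcal H:=\{y>y_0\}\). A cusp contributes \(w/y_0\le\eps^2w+1\) to
the area of \(\mathcal H\). By \Cref{lem:short}, both \(\mathcal H\) and
its closed \(1\)-neighborhood \(\mathcal H'\) have area \(\ll\eps^2g\).
So \(\mathcal B:=\mathcal N\cup\mathcal U\cup\mathcal H'\) has area
\(\ll\eps g\).

Let \(M\) be a large constant multiple of \(1/\eps\). Choose a smooth
function \(\beta\) on \(X\), depending only on \(y/y_0\), that equals
\(-M\) for \(y\le y_0\) and \(M\) for \(y\ge2y_0\), with
\(|dd^c\beta|\ll M\omega\). Define
\[
 U(x,x'):=
 \begin{cases}
 \max\bigl(\Psi_1(x,x'),\Psi_0(x,x')+\beta(x)\bigr)&\text{if }y(x)<3y_0(x),\\
 \Psi_0(x,x')+\beta(x)&\text{if }y(x)>2y_0(x).
 \end{cases}
\]
The two formulas agree on the overlap, by \eqref{eq:psi1} and (b).

We claim that if \(x\ne x'\) lie in \(X^\circ\), if \((x,x')\) is in the
support of \(\Psi_0\), and if \(U=\Psi_0+\beta\) at this point, then
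\(x,x'\in\mathcal B\). For \(x\in\mathcal H\) this follows from (c).
Suppose that \(x\notin\mathcal H\) and that one of the two points lies
outside \(\mathcal B\). Then \(N\le1\), so \Cref{lem:separation} and (b)
give \(\Psi_1\ge\Psi_0-O(1/\eps)>\Psi_0-M\). This proves the claim.

\emph{Restriction to \(Y\).} If \(Y\) is a fiber, then
\(Y\cdot\Delta=1\le\eps g\) by \Cref{lem:fixed}. Otherwise pull \(U\)
back to the normalization of \(Y\). Remove for the moment the finitely
many points at which \(x=x'\) or a coordinate is a cusp. A maximum of two
subharmonic functions is subharmonic, so the claim gives
\(dd^cU\ge-\nu\), where
\[
 \nu\ll\eps\,\Omega
 +\eps^{-O(1)}\mathbf 1_{\mathcal N\times\mathcal N}\,\Omega
 +\mathbf 1_{\mathcal B\times\mathcal B}\,\Omega
 +M\,\mathbf 1_{\mathcal H}(x)\,\omega_1 .
\]
The integral of \(\omega_i\) over the part of \(Y\) whose \(i\)-th
coordinate lies in a given set is \(\delta_i\) times the area of that
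set. Taking \(a\) large in \Cref{lem:short}, we find that \(\nu\) has
total mass \(\ll\eps g(\delta_1+\delta_2)\).

Since \(U\) is bounded above, the inequality \(dd^cU\ge-\nu\) extends
across the removed points. Near a point above \(\Delta\), the difference
\(U-\Psi_0\) is bounded. Hence \(dd^cU\) has an atom there, whose mass is
the local intersection multiplicity. As \(dd^cU\) has total mass zero,
\(Y\cdot\Delta\) is at most the mass of \(\nu\).
\end{proof}

\section{Nef classes and height inequalities}\label{sec:heights}

In this section and the next, \(X\) is any smooth projective curve over
\(\Qbar\) of genus \(g\ge2\), with a Belyi map of degree at most \(B\).
Then \(g\le B\). Sums over \(v\) run over the places of a large number
field, with the weights that define absolute heights.

\subsection{Admissible metrics}\label{subsec:admissible}
Embed \(X\) in its Jacobian \(J\) by \(x\mapsto x-\xi\), where
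\((2g-2)\xi\) is canonical. Let \(\Theta\) be the rigidified line bundle
of twice a symmetric theta divisor, with its canonical adelic metric. It
is ample and globally generated, and has degree \(2g\) on \(X\). We write
\(|x|^2=\langle x,x\rangle\) for its height.

We use the following results of Zhang \cite[\S\S3--5]{Zha93}; see also
\cite[Appendix~A]{Yua21}. At each place \(v\) there are a probability
measure \(\mu_v\) on the analytification of \(X\) and a Green function
\(\lambda_v\) such that
\begin{equation}\label{eq:jensen}
 \log\|\tau(x)\|_v=\int\log\|\tau\|_v\,d\mu_v
 -\sum_{z\in\operatorname{div}\tau}\lambda_v(z,x)
\end{equation}
for every nonzero section \(\tau\) of a power of \(\Theta|_X\). By
adjunction, the \(\lambda_v\) give a metric on the canonical bundle. Its
self-intersection \(\omega_a^2\) is nonnegative and at most the Arakelov
self-intersection of the dualizing sheaf. Its height \(h_\omega\) and
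the Green functions satisfy
\begin{align*}
 h_\omega(x)&=\frac{g-1}g|x|^2+\frac{\omega_a^2}{4g(g-1)},\\
 \sum_v\lambda_v(x,x')&=\frac{|x|^2+|x'|^2}{2g}-\langle x,x'\rangle
 -\frac{\omega_a^2}{4g(g-1)}\qquad(x\ne x').
\end{align*}
Infinitely many \(x\in X(\Qbar)\) have \(|x|^2\le\omega_a^2+1\). We call
these points \emph{small}.

Put \(c_v:=\sup(-\lambda_v)\ge0\). At a finite place, \(c_v\) is at most
the total length of the reduction graph. Javanpeykar
\cite[Theorems~1.1.1 and~3.4.5]{Jav14} bounded the sum of these lengths,
the Arakelov self-intersection and the archimedean \(c_v\) by
\(B^{O(1)}\). Thus
\begin{equation}\label{eq:belyi}
 \omega_a^2+\sum_vc_v\le B^{O(1)}.
\end{equation}
In particular, Mumford's inequality takes the form
\begin{equation}\label{eq:mumford}
 \langle x,x'\rangle\le\frac{|x|^2+|x'|^2}{2g}+B^{O(1)}\qquad(x\ne x').
\end{equation}

A symmetric rational matrix \(Q=(q_{ij})\) of size \(m\) defines a
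canonically metrized \(\mathbb Q\)-line bundle \(\Theta_Q\) on \(J^m\),
additively in \(Q\). Its height is
\(Q(x):=\sum_{i,j}q_{ij}\langle x_i,x_j\rangle\), and its class on
\(X^m\) is \(2g\sum_iq_{ii}F_i+2\sum_{i<j}q_{ij}P_{ij}\).

\subsection{The interpolation determinant}\label{subsec:determinant}
The next proof combines the complex of sections used by Faltings
\cite{Fal91} with the slope method of Bost \cite{Bos96}.

\begin{proposition}\label{prop:nef-height}
Let \(L=\sum_ia_iF_i-\sum_{i<j}b_{ij}P_{ij}\) be a nef real class on
\(X^m\), with \(a_i>0\) and \(b_{ij}^2\le a_ia_j\). Then every
\(x\in X(\Qbar)^m\) satisfies
\[
 \sum_{i<j}b_{ij}\langle x_i,x_j\rangle\le
 \frac1g\sum_ia_i|x_i|^2+(mB)^{O(m)}\max_ia_i .
\]
\end{proposition}

\begin{proof}
By continuity we may assume that \(L\) is rational and ample. Put
\(a:=\max a_i\), and define \(Q\) and \(Q'\) by
\[
 Q(x)=\frac3{4g}\sum_ia_i|x_i|^2-\sum_{i<j}b_{ij}\langle x_i,x_j\rangle,
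 \qquad Q'(x)=m\sum_ia_i|x_i|^2 .
\]
Then \(\Theta_Q\) has class \(L+\frac12\sum a_iF_i\), and \(Q'-Q\) is
positive definite. Let \(k\) be a large and sufficiently divisible
square. We call a family of positive numbers \((t_v)\) \emph{harmless} if
\(\sum_v\log\max(1,t_v)\) is bounded independently of \(k\). The bound
may depend on \(X\) and \(L\).

\emph{Sections.} By Lagrange's four-square theorem,
\(Q'-Q=W^{\mathsf t}W\) for a rational matrix \(W\) with \(4m\) rows. So
\(\Theta_{k(Q'-Q)}\) is the isometric pullback of
\(\Theta^{\boxtimes4m}\) under \(\sqrt k\,W:J^m\to J^{4m}\). Fix
\(p:=4mg+1\) sections of \(\Theta^{\boxtimes4m}\) without a common zero,
and let \(s_1,\ldots,s_p\) be their pullbacks to \(X^m\). The suprema of
\(\max_\alpha\|s_\alpha\|_v\) and of its inverse are harmless.

Next, fix a nonzero section \(\vartheta\) of \(\Theta\). Writing
\(q\ge1\) as a sum of at most four nonzero squares \(n_j^2\), we get a
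nonzero section \(\prod[n_j]^*\vartheta\) of \(\Theta^q\) with harmless
sup norms. Its translates under the elements of finite order of the theta
group have the same sup norms. They span \(H^0(J,\Theta^q)\), which is an
irreducible representation. For large \(q\) this space surjects onto
\(H^0(X,\Theta^q)\). Taking tensor products, we obtain a basis of
\[
 \mathscr F:=H^0(X^m,\Theta_{kQ'})^{\oplus p}
\]
whose largest sup norms are harmless. The dimension \(N\) of
\(\mathscr F\) is at most \(p\prod_i(2gkma_i)\). The map
\(\sigma\mapsto(\sigma s_\alpha)_\alpha\) identifies
\(\mathscr E:=H^0(X^m,\Theta_{kQ})\) with the space of
\((f_\alpha)\in\mathscr F\) such that
\(f_\alpha s_\beta=f_\beta s_\alpha\) for all \(\alpha,\beta\).

\emph{Functionals.} We construct a complete flag in \(\mathscr F\). Each
step is the kernel of a nonzero linear map from the preceding step to a
metrized line. There are three stages.
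\begin{enumerate}
\item[(1)] Points \(u\in X^m\) with small coordinates are Zariski dense.
 We can thus descend from \(\mathscr F\) to \(\mathscr E\) by maps of the
 form \((f_\alpha s_\beta-f_\beta s_\alpha)(u)\).
\item[(2)] List the multi-indices \(j\) with \(0\le j_i<ka_i/(4g)\) in an
 order refining the coordinatewise order. For each in turn, take the
 \(j\)-th Taylor coefficient \(\sigma^{(j)}(x)\). Once the earlier
 coefficients vanish, it is a well-defined element of the line
 \(\Theta_{kQ}|_x\otimes\bigotimes_i(T^*_{x_i}X)^{\otimes j_i}\).
\item[(3)] Descend to zero by maps of the form \(f_\alpha(u)\), with \(u\)
 as in (1).
\end{enumerate}
The maps in (2) are nonzero. Indeed, since \(L\) is ample,
\(\mathscr E\) contains a product \(\sigma_0\prod_i\tau_i\) with
\(\sigma_0(x)\ne0\), where \(\tau_i\) is a section of
\(\Theta^{ka_i/(4g)}\) on the \(i\)-th factor that vanishes to order
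exactly \(j_i\) at \(x_i\). The number of these maps is
\(N_0:=\prod_ika_i/(4g)\), so \(N/N_0\le p(8g^2m)^m\).

In (1) and (3), the operator norms are harmless, and the target lines
have arithmetic degree at most \(km^2aB^{O(1)}\) by \eqref{eq:belyi}. In
(2), the target has degree
\[
 kQ(x)+\sum_ij_ih_\omega(x_i)\le k\,h+kmaB^{O(1)},\qquad
 h:=\frac1g\sum_ia_i|x_i|^2-\sum_{i<j}b_{ij}\langle x_i,x_j\rangle .
\]

It remains to bound the operator norms in (2). Consider the sections of
\(\Theta^q|_X\) that vanish to order at least \(j_i\) at \(x_i\). By
\eqref{eq:jensen}, the \(j_i\)-th coefficient has norm at most
\(e^{2gqc_v}\) on this space. By the Hahn--Banach theorem, it extends to
all sections with an arbitrarily small increase of the norm. The
extension is the \(j_i\)-th Taylor coefficient plus a combination of
lower ones. Applying these extensions successively in the \(m\) variables
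to \(\sigma s_\alpha\) therefore gives \(\sigma^{(j)}(x)s_\alpha(x)\). We
choose \(\alpha\) with \(\|s_\alpha(x)\|_v\) maximal. Up to a harmless
factor, the operator norm is then at most \(\exp(2gkm^2a\,c_v)\).

\emph{The product formula.} Extend the \(N\) maps to \(\mathscr F\), and
take the determinant of their values on the basis. It is a nonzero
element of the tensor product of the target lines, independent of the
extensions. At each place we may choose extensions of nearly the same
norm. So the norm of the determinant is at most the product of the
operator norms and the norms of the basis vectors, times \(N!\) at
archimedean places. The product formula and \eqref{eq:belyi} give
\[
 0\le N_0\,k\,h+N\bigl(km^2aB^{O(1)}+o(k)\bigr).
\]
We divide by \(kN_0\) and let \(k\) tend to infinity.
\end{proof}

\section{Vojta's inequality on average}\label{sec:vojta}

Let \(m\ge2\), let \(n_1,\ldots,n_m\) be positive real numbers, and let
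\(b_{ij}=b_{ji}\) be real numbers with
\[
 |b_{ij}|\le b:=\frac1{4\sqrt{m(m+g)}}.
\]
For a subset \(I\subseteq\{1,\ldots,m\}\), consider on \(X^I\) the classes
\[
 N_I:=\sum_{i\in I}n_i^2F_i,\qquad
 L_I(t):=(1+t)N_I-\sum_{\substack{i<j\\i,j\in I}}b_{ij}n_in_jP_{ij}.
\]

\begin{lemma}\label{lem:intersection}
For \(t\ge0\) and \(k=|I|\ge1\), we have \(L_I(t)^k>0\) and
\[
 k\,L_I(t)^{k-1}\cdot N_I\le2k\,L_I(t)^k .
\]
\end{lemma}

\begin{proof}
Put \(b'_{ij}:=b_{ij}/(1+t)\). The class \(-P_{ij}\) is the K\"unneth
component of the diagonal in \(H^1\otimes H^1\). In a nonzero monomial of
top degree, each index therefore occurs either in one \(F_i\) or in two
of the \(P_{ij}\). The product of the classes \(-P_{ij}\) around a cycle
is \(-2g\). Hence \(L_I(t)^k=k!\,(1+t)^kZ_I\prod_{i\in I}n_i^2\), where
\[
 Z_I:=\sum_{\pi}(-g)^{\operatorname{cyc}\pi}\prod_{\pi(i)\ne i}b'_{i\pi(i)} .
\]
Here \(\pi\) runs over the permutations of \(I\), and
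\(\operatorname{cyc}\pi\) counts its cycles of length at least two.

We show by induction that \(Z_I\ge\frac12Z_{I\setminus i}>0\) for all
\(i\in I\), starting from \(Z_\emptyset=1\). Group the permutations by
the cycle through \(i\). At most \(m^{l-1}\) such cycles have length
\(l\). By induction, the complement \(I'\) of such a cycle has
\(Z_{I'}\le2^{l-1}Z_{I\setminus i}\). Since \(2mb\le1/2\), we obtain
\[
 |Z_I-Z_{I\setminus i}|\le g\,Z_{I\setminus i}\sum_{l\ge2}(2m)^{l-1}b^l
 \le4gmb^2Z_{I\setminus i}\le\tfrac14Z_{I\setminus i}.
\]
This completes the induction. The lemma follows, because
\[
 k\,L_I(t)^{k-1}\cdot N_I
 =k!\,(1+t)^{k-1}\prod_{i\in I}n_i^2\sum_{i\in I}Z_{I\setminus i}.
 \qedhere
\]
\end{proof}

We now follow the ampleness argument of \cite[\S4]{Fal91}. To keep track
of constants, we use Dyson's lemma in the form of Esnault and Viehweg
\cite[Theorem~0.4]{EV84}. Recall that the index of a polynomial at a
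point, for weights \(d_1,\ldots,d_k\), is the least value of
\(\sum j_i/d_i\) over its nonzero Taylor coefficients. Suppose that a
nonzero complex polynomial has partial degrees at most
\(d_1\ge\cdots\ge d_k\). Suppose also that it has index at least
\(\theta\in(0,1]\) at \(M\ge2\) points, no two of which agree in any
coordinate. Then
\begin{equation}\label{eq:dyson}
 M\,\frac{\theta^k}{k!}\le
 \prod_{j=1}^k\Bigl(1+(M-2)\sum_{i>j}\frac{d_i}{d_j}\Bigr).
\end{equation}

\begin{proposition}\label{prop:nef}
There is \(\Lambda\le(mg)^{O(m^2)}\) such that, if
\(n_i^2\ge\Lambda n_{i+1}^2\) for all \(i<m\), then \(L_I(|I|/(8m))\) is
nef for every nonempty \(I\).
\end{proposition}

\begin{proof}
Set
\[
 \eta:=\frac1{4m},\qquad \theta:=\frac1{32mg^2(g+1)^m},\qquad
 M:=\Bigl\lceil\frac{3\,m!}{\theta^m}\Bigr\rceil,\qquad \Lambda:=m^2M .
\]
By continuity we may assume that the \(n_i\) and \(b_{ij}\) are rational.
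We use induction on \(k=|I|\), the case \(k=1\) being clear. Let \(t\) be
minimal with \(L_I(t)\) nef. We have \(t\le g\), since \(L_I(g)\) is the
class of \(\Theta_Q\) for a positive definite \(Q\). Suppose that
\(t>k\eta/2\).

There is an irreducible curve \(Y\subset X^I\) with
\(L_I(t-\eta/2)\cdot Y<0\). By induction, no coordinate is constant on
\(Y\). By \Cref{lem:intersection} and Siu's criterion
\cite[Theorem~2.2.15]{Laz04}, the class \(L_I(t-\eta)\) is big. Choose a
rational \(t'\) between \(t-\eta\) and \(t-3\eta/4\), and a nonzero
section \(\sigma\) of a line bundle of class \(qL_I(t')\), with
\(q\ge1\). Its partial degrees are \(D_i:=q(1+t')n_i^2\).

Among the derivatives \(\partial^j\sigma\) that do not vanish identically
on \(Y\), take one with \(\sum j_i/D_i\) minimal. Its restriction to
\(Y\) is a nonzero section of the line bundle twisted by the \(j_i\)-th
powers of the canonical bundles of the factors. Hence
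\[
 (2g-2)\sum_ij_i\delta_i\ge-qL_I(t')\cdot Y>\frac{q\eta}4\sum_in_i^2\delta_i .
\]
So \(j_i/D_i\ge1/(32mg^2)\) for some \(i\), and the index of \(\sigma\)
along \(Y\) is at least \(1/(32mg^2)\).

Take a map \(X\to\mathbb P^1\) of degree \(l\le g+1\), and push the
divisor of \(\sigma\) forward to \((\mathbb P^1)^I\). The result has
partial degrees \(d_i=l^{k-1}D_i\). The product map is \'etale at a
general point of \(Y\), so the index at its image is at least \(\theta\).
We apply \eqref{eq:dyson} to \(M\) such images. The left-hand side is at
least \(3\), and the right-hand side is at most \(\exp(m^2M/\Lambda)<3\).
This is a contradiction.
\end{proof}

\begin{corollary}\label{cor:vojta}
There is \(\Lambda_m\le(mB)^{O(m^2)}\), nondecreasing in \(m\), such that
if \(n_i^2\ge\Lambda_mn_{i+1}^2\) for all \(i<m\), then every
\(x\in X(\Qbar)^m\) satisfies
\[
 \sum_{i<j}n_in_j|\langle x_i,x_j\rangle|\le
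 \frac{8\sqrt{m(m+g)}}g\sum_in_i^2|x_i|^2+\Lambda_mn_1^2 .
\]
\end{corollary}

\begin{proof}
Take \(b_{ij}=\pm b\), with the sign of \(\langle x_i,x_j\rangle\), and
\(I=\{1,\ldots,m\}\). The class \(L_I(1)\) is nef by \Cref{prop:nef}.
Apply \Cref{prop:nef-height} to it, and divide by \(b\).
\end{proof}

\section{Counting sums of conjugates}\label{sec:counting}

\subsection{Divisors of small degree}\label{subsec:divisors}
We shall use a standard bound for spherical codes.

\begin{lemma}\label{lem:code}
A set of unit vectors in \(\mathbb R^r\) with pairwise inner products at
most \(\alpha:=(2r)^{-1/2}\) has at most \(5r^{3/2}\) elements.
\end{lemma}

\begin{proof}
The Gram matrix \((t_{ij})\) of any \(N\) unit vectors in \(\mathbb R^r\)
is positive semidefinite, of trace \(N\) and rank at most \(r\). Hence
\begin{equation}\label{eq:gram}
 \sum_{i,j}t_{ij}^2\ge N^2/r,\qquad \sum_{i,j}t_{ij}^3\ge0 .
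\end{equation}
The polynomial \((t-\alpha)(t+2\alpha)^2=t^3+3\alpha t^2-4\alpha^3\) is
nonpositive for \(t\le\alpha\). Summing it over all \(t_{ij}\) gives
\(N(1+3\alpha)\ge N^2(3\alpha/r-4\alpha^3)=N^2\alpha/r\).
\end{proof}

Let \(X\), \(g\) and \(B\) be as in \Cref{sec:heights}. For an effective
divisor \(Z=x_1+\cdots+x_k\) on \(X\), with repetitions allowed, we set
\[
 [Z]:=\sum_i(x_i-\xi)\in J(\Qbar)\otimes\mathbb R,\qquad
 E(Z):=\sum_i|x_i|^2 .
\]

\begin{proposition}\label{prop:count}
There is an absolute constant \(\kappa_2\) with the following property.
Let \(d,r\) be positive integers with
\begin{equation}\label{eq:range}
 g\le r\le10^{-4}g^{3/2}d^{-4}.
\end{equation}
Suppose that \(Y\cdot\Delta\le g(\delta_1+\delta_2)/(8d)\) for every
irreducible curve \(Y\ne\Delta\) in \(X\times X\). Let \(\mathcal Z\) be
a set of effective divisors of degree at most \(d\) with pairwise
disjoint supports. If their classes \([Z]\) span a space of dimension at
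most \(r\), and if \(E(Z)\ge B^{\kappa_2}\) for all \(Z\in\mathcal Z\),
then \(|\mathcal Z|\le B^{\kappa_2}\).
\end{proposition}

\begin{proof}
By \eqref{eq:range} we have \(8d\le g\le B\) and \(r\le B^2\).

\emph{No cancellation.} The class \(\frac g{8d}(F_1+F_2)+P_{12}\) is nef,
by the hypothesis and because \(\Delta^2<0\). For all
\(x,x'\in X(\Qbar)\), \Cref{prop:nef-height} gives
\[
 \langle x,x'\rangle\ge-\frac{|x|^2+|x'|^2}{8d}-B^{O(1)} .
\]
Sum this over the pairs of points of \(Z\in\mathcal Z\). If \(\kappa_2\)
is large, we obtain
\begin{equation}\label{eq:no-cancellation}
 |[Z]|^2\ge\tfrac34E(Z)-d^2B^{O(1)}\ge\tfrac12E(Z).
\end{equation}
We write \(t(Z,Z')\) for the cosine of the angle between \([Z]\) and
\([Z']\).

\emph{Comparable heights.} Let \(Z\ne Z'\) be elements of \(\mathcal Z\)
with \(E(Z),E(Z')\in[E,2E]\). Their supports are disjoint, so
\eqref{eq:mumford} gives
\[
 \langle[Z],[Z']\rangle\le2dE/g+d^2B^{O(1)}\le3dE/g .
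\]
By \eqref{eq:no-cancellation} and \eqref{eq:range},
\(t(Z,Z')\le6d/g\le(2r)^{-1/2}\). By \Cref{lem:code}, each dyadic
interval contains \(E(Z)\) for at most \(5r^{3/2}\) elements of
\(\mathcal Z\).

\emph{Distant heights.} Put \(\Lambda:=\Lambda_{2r}\). Suppose that there
are \(Z_1,\ldots,Z_{2r}\in\mathcal Z\) such that the numbers
\(E_i:=E(Z_i)\) satisfy \(E_1\ge g\Lambda\) and
\(E_{i+1}\ge\Lambda E_i\). Write \(t_{ij}:=t(Z_i,Z_j)\). Take any
\(m\ge2\) of these divisors. Apply \Cref{cor:vojta} with
\(n_i=E_i^{-1/2}\), and average over all choices of a point \(x_i\) in
each \(Z_i\). The average of \(n_i^2|x_i|^2\) is at most one. By
\eqref{eq:no-cancellation}, the average of
\(n_in_j|\langle x_i,x_j\rangle|\) is at least \(|t_{ij}|/(2d^2)\). Hence
\[
 \sum_{i<j}|t_{ij}|\le\frac{18\,d^2m\sqrt{m(m+g)}}g ,
\]
where the sum runs over the chosen indices. For \(m=2\) this says that
every \(|t_{ij}|\) with \(i\ne j\) is at most \(72d^2g^{-1/2}\). For
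\(m=2r\ge2g\) it says that \(\sum_{i<j}|t_{ij}|\le92d^2r^2/g\). Together
with \eqref{eq:gram}, these bounds give
\[
 2r\le\sum_{i\ne j}t_{ij}^2\le2\cdot72\cdot92\,d^4r^2g^{-3/2},
\]
contrary to \eqref{eq:range}.

So there is no such sequence. The numbers \(E(Z)\) therefore meet only
\(O(r\log(g\Lambda))=O(r^3\log B)\) dyadic intervals, and
\(|\mathcal Z|\ll r^{9/2}\log B\).
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proofs}

\begin{proof}[Proof of \Cref{thm:height}]
By \Cref{lem:vector} it is enough to treat the set \(\mathcal S\). We may
assume that \(d\ge2\). Let \(n\) be the least power of \(\ell\) exceeding
\(d^{\kappa_3}\), where \(\kappa_3\) is a large constant. Each
\(s\in\mathcal S\) lifts to a point \(s'\) of \(S_n\) with
\(K(s')=K(s)\), given by the reduction of a primitive invariant vector.
The scheme \(S_n\) has at most \(n^{\dim V}\) geometric components. We
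may thus restrict attention to the \(s\) of degree at most \(d\) whose
chosen lift lies on a given one, say \(S''\), and assume that there is
such an \(s\).

Since \(V_{\mathbb Z}\) descends to \(C\), there is a map of degree
\(O(1)\) from \(S''\) to a cover \(X\) of level \(n\). By
\Cref{lem:fixed}, its genus satisfies
\(n^{\kappa_0}\ll g\ll n^{\dim V}\), and \(X\) has a Belyi map of degree
\(B\ll g\). Let \(S'\) be the connected component over \(K\) containing
\(S''\). It has a point of degree at most \(d\), and hence at most \(d\)
geometric components. So \(\deg(S'/S)\le dg\).

The closed point of \(S'\) defined by \(s'\) cuts out an effective
divisor of degree at most \(d\) on \(S''\). Let \(Z_s\) be its
pushforward to \(X\). The classes \([Z_s]\) lie in a homomorphic image of
\(\Pic(\overline{S'})\). By \Cref{lem:rank}, they span a space of
dimension at most \(r\), for an integer \(r\) with \(g\le r\ll dg\). If
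\(\kappa_3\) is large, then \eqref{eq:range} holds, and
\Cref{prop:repulsion} applies with \(\eps=1/(8d)\).

The divisor attached to one closed point meets those attached to at most
\(O(d)\) others. By \Cref{prop:count}, applied to a maximal disjoint
subfamily, only \(O(d^2B^{\kappa_2})\) of our points \(s\) have
\(E(Z_s)\ge B^{\kappa_2}\).

For the other points, the image \(x\in X\) of \(s'\) has
\(|x|^2<B^{\kappa_2}\). Pushforward along \(X\to\overline C\) multiplies
N\'eron--Tate heights by at most the degree of this map, which is less
than \(g\). By the Hurwitz formula, it takes \(\xi\) to a combination of
the canonical class and the cusps of \(\overline C\) with bounded
rational coefficients. Hence the image of \(s\) in \(\overline C\) has
N\'eron--Tate height \(\ll gB^{\kappa_2}\). Since \(\overline C\) has
genus at least two and \(\overline S\to\overline C\) is finite, we get
\(h_S(s)\ll gB^{\kappa_2}\). As \(g\le B\le d^{O(1)}\), the theorem
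follows.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}]
Suppose that \(G_s\) is open in \(G\). Then every endomorphism of \(A_s\)
commutes with a subgroup of finite index of the monodromy. By the theorem
of the fixed part \cite[\S4.1]{Del71}, it extends to an endomorphism of
\(A\) over a finite cover of \(S\). Exceptional points are therefore
\(\ell\)-exceptional. By \Cref{thm:height} with \(\ell=2\), all but
\(O(d^\kappa)\) of those of degree at most \(d\) have height
\(O(d^\kappa)\). Masser's estimate \eqref{eq:masser} bounds the number of
the latter by a polynomial in \(d\).
\end{proof}

\begin{proof}[Proof of \Cref{cor:modular}]
A finite cover of a dense open subset of \(\mathcal C\) carries elliptic
schemes \(E_1,E_2\) whose \(j\)-invariants are the two coordinates. By
hypothesis their geometric generic fibers are not isogenous. So every
zero of a \(\Phi_N\) in this open subset lifts to an exceptional point of
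\(E_1\times E_2\), and \Cref{thm:main} applies. A non-CM point is a zero
of at most one \(\Phi_N\), which gives the last assertion.
\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[And89]{And89} Y.~Andr\'e, \emph{\(G\)-functions and geometry},
Aspects of Mathematics E13, Vieweg, 1989.

\bibitem[And92]{And92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed
Hodge structures and the theorem of the fixed part}, Compositio Math.
\textbf{82} (1992), 1--24.

\bibitem[BB66]{BB66} W.~Baily and A.~Borel, \emph{Compactification of
arithmetic quotients of bounded symmetric domains}, Ann. of Math.
\textbf{84} (1966), 442--528.

\bibitem[BT16]{BT16} B.~Bakker and J.~Tsimerman, \emph{\(p\)-torsion
monodromy representations of elliptic curves over geometric function
fields}, Ann. of Math. \textbf{184} (2016), 709--744.

\bibitem[Bor72]{Bor72} A.~Borel, \emph{Some metric properties of
arithmetic quotients of symmetric spaces and an extension theorem},
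J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem[Bos96]{Bos96} J.-B.~Bost, \emph{P\'eriodes et isog\'enies des
vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque
\textbf{237} (1996), 115--161.

\bibitem[CT13]{CT13} A.~Cadoret and A.~Tamagawa, \emph{A uniform open
image theorem for \(\ell\)-adic representations, II}, Duke Math. J.
\textbf{162} (2013), 2301--2344.

\bibitem[DO21]{DO21} C.~Daw and M.~Orr, \emph{Unlikely intersections with
\(E\times\mathrm{CM}\) curves in \(\mathcal A_2\)}, Ann. Sc. Norm. Super.
Pisa Cl. Sci. \textbf{22} (2021), 1705--1745.

\bibitem[DO25]{DO25} C.~Daw and M.~Orr, \emph{Zilber--Pink in a product
of modular curves assuming multiplicative degeneration}, Duke Math. J.
\textbf{174} (2025), 2877--2926.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ.
Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura:
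interpr\'etation modulaire, et techniques de construction de mod\`eles
canoniques}, Proc. Sympos. Pure Math. \textbf{33}, part~2 (1979),
247--289.

\bibitem[EV84]{EV84} H.~Esnault and E.~Viehweg, \emph{Dyson's lemma for
polynomials in several variables (and the theorem of Roth)}, Invent.
Math. \textbf{78} (1984), 445--490.

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur
abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73}
(1983), 349--366.

\bibitem[Fal91]{Fal91} G.~Faltings, \emph{Diophantine approximation on
abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem[Gri70]{Gri70} P.~Griffiths, \emph{Periods of integrals on
algebraic manifolds, III}, Publ. Math. IH\'ES \textbf{38} (1970),
125--180.

\bibitem[Hab10]{Hab10} P.~Habegger, \emph{Weakly bounded height on
modular curves}, Acta Math. Vietnam. \textbf{35} (2010), 43--69.

\bibitem[HT12]{HT12} J.-M.~Hwang and W.-K.~To, \emph{Injectivity radius
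and gonality of a compact Riemann surface}, Amer. J. Math. \textbf{134}
(2012), 259--283.

\bibitem[Jav14]{Jav14} A.~Javanpeykar, \emph{Polynomial bounds for
Arakelov invariants of Belyi curves}, with an appendix by P.~Bruin,
Algebra Number Theory \textbf{8} (2014), 89--140.

\bibitem[Kob98]{Kob98} S.~Kobayashi, \emph{Hyperbolic complex spaces},
Springer, 1998.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic
geometry, I}, Springer, 2004.

\bibitem[Mas96]{Mas96} D.~Masser, \emph{Specializations of endomorphism
rings of abelian varieties}, Bull. Soc. Math. France \textbf{124} (1996),
457--476.

\bibitem[Mum65]{Mum65} D.~Mumford, \emph{A remark on Mordell's
conjecture}, Amer. J. Math. \textbf{87} (1965), 1007--1016.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Quaternionic division points on
curves in the Siegel threefold}, preprint, September 2026.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Effective Zilber--Pink for mixed
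Shimura varieties}, preprint, December 2026, as cited in
arXiv:2612.22702.

\bibitem[Pap26]{Pap26} G.~Papas, \emph{The Zilber--Pink conjecture for
curves in \(Y(1)^3\)}, arXiv:2611.39180.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et
groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Voj91]{Voj91} P.~Vojta, \emph{Siegel's theorem in the compact
case}, Ann. of Math. \textbf{133} (1991), 509--548.

\bibitem[Yua21]{Yua21} X.~Yuan, \emph{Arithmetic bigness and a uniform
Bogomolov-type result}, arXiv:2108.05625.

\bibitem[Zha93]{Zha93} S.~Zhang, \emph{Admissible pairing on a curve},
Invent. Math. \textbf{112} (1993), 171--193.

\end{thebibliography}

\end{document}
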